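\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\renewcommand{\phi}{\varphi}
\newcommand{\dd}{\mathfrak d}
\newcommand{\m}{\mathfrak m}
\newcommand{\E}{\mathcal E}
\newcommand{\tX}{\widetilde X}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\cha}{char}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Pic}{Pic}

\title[Conductors and minimal discriminants]{Conductors and minimal discriminants of hyperelliptic curves: Arbitrary residue fields and the optimal converse}
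\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare the Artin conductor and the minimal discriminant of a hyperelliptic curve $C$ of genus $g$ over a discretely valued field $K$. We prove that $-\Art(C/K)\le\nu(\Delta_C)$ with no hypothesis on the residue field, which may be imperfect and of any characteristic. For perfect residue fields we find the smallest constant $c(g)$ such that $\nu(\Delta_C)\le c(g)(-\Art(C/K))$. It is quadratic in $g$, which answers a question of Srinivasan. We also express the difference of the two invariants in terms of the minimal regular model and its hyperelliptic involution.
\end{abstract}

\maketitle

\section{Introduction}
This paper compares two integers that measure the bad reduction of a hyperelliptic curve. Let $(R,\nu)$ be any discrete valuation ring, with fraction field $K$ and residue field $k$. Let $C/K$ be a smooth, projective, geometrically connected curve of genus $g\ge1$, and put $H=H^1(C_{\overline K},\Q_\ell)$ for a prime $\ell\neq\cha k$. The Artin conductor of a regular model $Z$ of $C$ is defined by
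\[
-\Art(Z)=\chi(Z_{\overline k})-\chi(Z_{\overline K})+\delta,\qquad
\delta=\int_1^\infty\dim\bigl(H/H^{G^\rho}\bigr)\,d\rho .
\]
Here $(G^\rho)$ is the non-logarithmic ramification filtration of Abbes and Saito \cite{AS}. Thus $2g+\delta$ is the total dimension of $H$, and $\delta$ is the usual Swan conductor when $k$ is perfect. We write $\Art(C/K)$ for the Artin conductor of the minimal regular model $X$.

A hyperelliptic curve has integral Weierstrass equations $y^2+Q(x)y=P(x)$, where $P,Q\in R[x]$ have degrees at most $2g+2$ and $g+1$. The discriminant of such an equation is $2^{-4(g+1)}\disc(4P+Q^2)$, where $4P+Q^2$ is treated as a form of degree $2g+2$. This is a polynomial over $\Z$ in the coefficients \cite{Liu96}. Its least valuation over all integral equations is the minimal discriminant $\nu(\Delta_C)$.

Srinivasan \cite{Sri19} proved that $-\Art(C/K)\le\nu(\Delta_C)$ when $k$ is perfect and $\cha k>2g+1$. Obus and Srinivasan \cite{OS} weakened the second condition to $\cha k\ne2$. We show that no condition is needed.

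\begin{thm}\label{Tmain}
Let $C$ be a hyperelliptic curve of genus $g\ge1$ over an arbitrary discretely valued field $K$. Then
\[ -\Art(C/K)\le\nu(\Delta_C). \]
\end{thm}

In particular, the inequality holds along every divisor on the base of a family of hyperelliptic curves over a normal noetherian scheme of any dimension. The main difficulty is the case of imperfect $k$, where Saito's conductor formula \cite{Sai88} is false. The theorem would fail with the logarithmic Swan conductor in place of $\delta$ (Example~\ref{Elog}).

\subsection{The inequality in the other direction}
Srinivasan \cite[\S1]{Sri19} asked whether $\nu(\Delta_C)\le c(g)(-\Art(C/K))$ for an explicit quadratic function $c(g)$, when $k$ is perfect. We determine the best such function.

\begin{thm}\label{Tconverse}
Let $C/K$ be hyperelliptic of genus $g\ge2$, and let $k$ be perfect of any characteristic. Then
\[
\nu(\Delta_C)\le c(g)\,(-\Art(C/K)),\qquad
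c(g)=\begin{cases}2g^2+6g+2&\text{if $g$ is even,}\\ 21&\text{if $g=3$,}\\ 2g(g-1)&\text{if $g\ge5$ is odd.}\end{cases}
\]
If $k$ is algebraically closed and $g$ is even, then $c(g)$ can be replaced by $2g(g+1)$. In every genus, each of these bounds is attained by a curve with bad reduction.
\end{thm}

With these constants, the hypothesis that $k$ is perfect cannot be removed (Example~\ref{Eimperfect}). We do not decide whether a larger quadratic function works for imperfect $k$.

\subsection{A combinatorial formula for the difference}
Theorem~\ref{Tconverse} comes from an exact formula. Let $F$ be the special fiber of $X$ and let $\iota$ be the hyperelliptic involution. Let $M$ be the group of vertical divisors on $X$ that are pullbacks of Weil divisors on $X/\iota$.

\begin{thm}\label{Tformula}
Let $k$ be algebraically closed and let $g\ge2$. Assume that $F\notin2M$, as is the case if $g$ is even or $C(K)\ne\emptyset$. Then $M/\Z F$ has an orthogonal basis $\mathcal S$ of vectors of square $-1$ or $-2$, unique up to signs. If $d(S)$ is the distance from $\omega_{X/R}\cdot S$ to the nearest multiple of $2g-2$, then
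\[
\nu(\Delta_C)+\Art(C/K)=\sum_{S\in\mathcal S}w(S),\qquad
w(S)=\begin{cases}2(d(S)+1)(d(S)+2)-1&\text{if }S^2=-1,\\ (d(S)+1)(d(S)+2)-2&\text{if }S^2=-2.\end{cases}
\]
\end{thm}

When $F\in2M$ there is one more term, given in Proposition~\ref{Pformula}. An interpretation of this difference was asked for in \cite[\S1.2]{OS}.

\subsection{Earlier work on conductor-discriminant inequalities}
The following results all assume that $k$ is perfect. For elliptic curves the two invariants agree, by the formula of Ogg and Saito \cite{Sai88}. Liu \cite{Liu94} proved the inequality in genus $2$ and computed the difference. In higher genus, the case of rational Weierstrass points \cite{Sri15} preceded \cite{Sri19} and \cite{OS}. Obus, Srinivasan and Stewart \cite{OSS,Ste} have extended the inequality to cyclic covers of $\P^1$ of degree prime to $\cha k$. For semistable curves, Kausz \cite{Kau} and Maugeais \cite{Mau} compare the conductor with a different discriminant.

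\subsection{Outline of this paper}
Sections~\ref{Sconductor} and~\ref{Smodel} compute how the Deligne discriminant of a double cover changes as the cover is resolved. Section~\ref{Sperfect} proves Theorem~\ref{Tmain}. In residue characteristic $2$, the residue field can be made perfect by repeatedly adjoining square roots. Each such base change of $X$ is itself a double cover of $X$, so the same computation controls it.

Section~\ref{Sminimal} finds the contractible curves on the resolved model and proves Theorem~\ref{Tformula}. In one exceptional case a whole chain of curves is contracted, and Section~\ref{Swild} bounds its length by the conductor. Section~\ref{Sconverse} proves Theorem~\ref{Tconverse}.

\subsection{Related work}
We use Horikawa's canonical resolution of double covers \cite{Hor}, which is treated in characteristic $2$ in \cite{Lie,Liu25}. Over $\C$, Theorem~\ref{Tformula} is a form of Xiao's theory of singularity indices \cite{Xiao}. Our pairs are his singularities of type $(2j+1\to2j+1)$, and our exceptional case corresponds to his index $s_{g+2}$. The idea of comparing the Deligne discriminants of a singular model and its resolution appears in Eriksson's work \cite{Eri}. The passage to a generic perfect residue field goes back to Borger \cite{Bor}, and we use it in the form given by Saito \cite{Sai23}. Minimal Weierstrass models and the paths between them are studied by Liu in \cite{Liu96,Liu26}. We reprove the facts about them that we need.

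\subsection{Notation}
Let $t$ be a uniformizer of $R$. A \emph{model} is a flat projective $R$-scheme with the given smooth generic fiber that is locally a complete intersection. We write $n(Z)$ for the number of irreducible components of $Z_{\overline k}$. If $Z$ is regular, $K_Z$ denotes a relative canonical divisor, and intersection numbers are degrees over $k$.

We use the standard facts about regular models in \cite[Chapter~9]{Liu02}. The intersection form on vertical divisors is negative semidefinite. In genus at least $1$, a component $T$ has $K_Z\cdot T<0$ exactly when it is an exceptional curve of the first kind, and distinct exceptional curves are disjoint. So $Z$ is minimal exactly when $K_Z$ is nef.

\section{The Artin conductor and the Deligne discriminant}\label{Sconductor}

\subsection{Making the residue field perfect}
Saito defines a class of extensions $K'/K$ of henselian discretely valued fields, called \emph{tangentially dominant}. We need the following facts \cite[Propositions 1.1.10, 1.1.12 and 4.2.4]{Sai23}. For such an extension, $G_{K'}^\rho\to G_K^\rho$ is surjective for all $\rho>1$. The class is closed under composition. It contains every extension with ramification index $1$ and separable residue extension, and it contains the extension $K^\sharp/K$ described below.

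Extensions with ramification index $1$ and separable residue extension also preserve normal, regular and minimal regular models. So they preserve $\Art(C/K)$, and they cannot increase $\nu(\Delta_C)$. \emph{Until the proof of Theorem~\ref{Tconverse}, we therefore assume that $R$ is complete and $k$ is separably closed.}

If $k$ is perfect, put $R^\sharp=R$. Otherwise let $p=\cha k$, and let $(a_i)$ lift a $p$-basis of $k$. Take indeterminates $(u_i)$, and let $R_0$ be the completed strict henselization of $R[(u_i)]_{(t)}$. The elements $a_i-tu_i$ and $u_i$ lift a $p$-basis of the residue field of $R_0$. Adjoin compatible $p$-power roots of all of them to obtain $R^\sharp$, with fraction field $K^\sharp$. This is a henselian discrete valuation ring with uniformizer $t$ and algebraically closed residue field.

The map $G_{K^\sharp}\to G_K$ is surjective on wild inertia by the facts above, and on tame quotients because $t$ remains a uniformizer. Hence it is surjective. It follows that $\delta$ and the conductor exponent
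\[ \phi=2g-\dim H^{G_K}+\delta \]
are the same over $K$ and over $K^\sharp$.

\begin{lemma}\label{Lcomponents}
For a regular model $Z$ we have $\dim H^1(Z_{\overline k},\Q_\ell)=\dim H^{G_K}$. Consequently $-\Art(Z)=n(Z)-1+\phi$.
\end{lemma}
\begin{proof}
The usual argument does not need $k$ to be perfect. By proper base change and Kummer theory, the two spaces are, up to twist, the rational Tate modules of $\Pic Z$ and $\Pic C$. These agree, because the kernel of $\Pic Z\to\Pic C$ is finitely generated, and a fixed power of every line bundle of degree $0$ on $C$ extends with degree $0$ on all components.
\end{proof}

\subsection{The Deligne discriminant}
For a model $V$, put $\lambda_j(V)=\det R\Gamma(V,\omega_{V/R}^{j})$. For smooth families of curves, Mumford and Deligne give an isomorphism $\lambda_2\cong\lambda_1^{13}$ compatible with base change. Using it on the generic fiber, define the integer $\dd(V)$ by $\lambda_2(V)=t^{\dd(V)}\lambda_1(V)^{13}$. It is unchanged by extensions of $R$ with ramification index $1$. Saito's formula \cite[Theorem~1]{Sai88} states that
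\begin{equation}\label{Esaito}
\dd(Z)=-\Art(Z)\quad\text{if $Z$ is regular and $k$ is algebraically closed.}
\end{equation}

Suppose that two line bundles on models agree on the generic fiber. If $\det R\Gamma$ of the second is $t^e$ times that of the first, we call $e$ the \emph{drop}. If $\lambda_1$ and $\lambda_2$ drop by $e_1$ and $e_2$, then $\dd$ decreases by $13e_1-e_2$. For a vertical divisor $G$ on a regular model $Y$, Riemann--Roch shows that the drop from $\O(D)$ to $\O(D-G)$ is
\begin{equation}\label{ERR}
D\cdot G-\tfrac12\,G\cdot(G+K_Y).
\end{equation}
Let $Y'\to Y$ be the blowup of a closed point of degree $q$ over $k$, with exceptional curve $E$. Pullback has drop $0$, so the drop from $\O_Y(D)$ to $\O_{Y'}(D+jE)$ is $qj(j-1)/2$. In particular,
\begin{equation}\label{Eblowup}
\dd(Y')=\dd(Y)+q,\qquad\text{whereas}\qquad n(Y')=n(Y)+1.
\end{equation}
This shows that \eqref{Esaito} fails for imperfect $k$.

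An integral Weierstrass equation defines a flat double cover $W\to\P^1_R$, called a \emph{Weierstrass model}, and every flat double cover extending $C\to\P^1_K$ arises in this way. Let $\Delta_W$ be the discriminant of the equation.

\begin{lemma}\label{Lweier}
We have $\dd(W)=\nu(\Delta_W)$.
\end{lemma}
\begin{proof}
Consider the universal equation, over the polynomial ring over $\Z$ in the coefficients of $P$ and $Q$. Its discriminant $\Delta$ is invertible exactly where the curve is smooth \cite{Liu96}. It is irreducible over $\Q$, and it is primitive because smooth hyperelliptic curves exist in every characteristic. So in bases of $\lambda_1$ and $\lambda_2$, the Mumford--Deligne isomorphism is multiplication by $\pm\Delta^e$ for some integer $e$. The model $y^2=x^{2g+2}-t$ over $\C[[t]]$ is regular and has $-\Art=\nu(\Delta)=2g+1$. Hence $e=1$ by \eqref{Esaito}.
\end{proof}

\section{An explicit regular model}\label{Smodel}
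In this section $R'$ is either $R$ or a discrete valuation ring of degree $2$ over $R$ with uniformizer $t$. Let $Y$ be a regular model of a curve over $R$, let $V$ be a model of a curve over $R'$, and let $\pi\colon V\to Y$ be a finite flat $R$-morphism of degree $2$. Write $\pi_*\O_V/\O_Y=\O(-L)$. Then $\omega_{V/R'}\cong\omega_{V/R}=\pi^*\O(K_Y+L)$. The normalization $V^\nu$ is again flat over $Y$, and passing to it replaces $L$ by $L-G$ for an effective vertical divisor $G$.

\begin{lemma}\label{Ldouble}\hfill
\begin{enumerate}
\item[(a)] $[R':R]\,(\dd(V)-\dd(V^\nu))=8L\cdot G+2K_Y\cdot G-4G^2$.
\item[(b)] Let $V$ be normal, let $Y'$ be the blowup of $Y$ at a closed point $y$ of degree $q$, and let $V'$ be the normalization of $V\times_YY'$. Then $L$ is replaced by $L-mE$ for an integer $m=m(y)\ge0$, and
\[ [R':R]\,(\dd(V)-\dd(V'))=q(m-1)(4m+2). \]
Computed over $R$, the drop of $\lambda_1$ is $qm(m-1)/2$.
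\end{enumerate}
\end{lemma}
\begin{proof}
A drop computed over $R$ is $[R':R]$ times the drop over $R'$. Put $D=K_Y+L$. The sheaf $\pi_*\omega_V$ is an extension of $\O(K_Y)$ by $\O(D)$, and $\pi_*\omega_V^2$ is an extension of $\O(D+K_Y)$ by $\O(2D)$.

In (a), $D$ becomes $D-G$. By \eqref{ERR}, the total decrease is $8D\cdot G-6K_Y\cdot G-4G^2$, as claimed. In (b), $K_Y$ becomes $K_Y+E$ and $D$ becomes $D+(1-m)E$. The total decrease is
\[ \tfrac q2\bigl(13m(m-1)-(2m-2)(2m-1)-(m-2)(m-1)\bigr)=q(m-1)(4m+2).\qedhere \]
\end{proof}

The \emph{canonical resolution} of a normal $V$ repeats the operation in (b) at points $y$ that lie under singular points.

\begin{lemma}\label{Lresolution}
Every step has $m\ge1$, and the process ends with a regular model $\widetilde V$. In particular $\dd(\widetilde V)\le\dd(V)$.
\end{lemma}
\begin{proof}
Near $y$, the cover is given by $z^2+\alpha z+\beta=0$. Suppose it is singular above $y$. Then the fiber over $y$ is not reduced, so after translating $z$ we have $\alpha,\beta\in\m_y$, and singularity forces $\beta\in\m_y^2$. Thus $z$ is integral over $\m_y\O_V$. It follows that $m\ge1$ and that $V'$ is the normalized blowup of the singular point. Lipman's theorem \cite{Lip} says that a sequence of such normalized blowups of an excellent normal surface terminates.
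\end{proof}

By Lemma~\ref{Lweier} and Lemma~\ref{Ldouble}(a), normalizing a Weierstrass model that is not normal lowers $\nu(\Delta_W)$ by a positive multiple of $8g+4$. So minimal Weierstrass models are normal. From now on $W$ is a normal Weierstrass model of $C$, and $\pi\colon\tX\to Y$ is its canonical resolution.

\section{Reduction to a perfect residue field}\label{Sperfect}

\begin{prop}\label{Ptwo}
Suppose that $\cha k=2$. Let $X$ be the minimal regular model of any curve of genus at least $1$. Then $-\Art(X)\le\dd(X)$.
\end{prop}
\begin{proof}
Put $\psi(R)=\dd(X)-n(X)$, and define $\psi(R')$ in the same way using the minimal regular model over an extension $R'$. By Lemma~\ref{Lcomponents}, we must show that $\psi(R)\ge\phi-1$. By \eqref{Esaito} we may assume that $k$ is imperfect.

Let $R'=R[z]/(z^2-a)$, where the residue of $a$ is not a square. We claim that $\psi(R')\le\psi(R)$. The model $V=X\otimes_RR'$ has $\dd(V)=\dd(X)$, and it is a flat double cover of $X$ with $L=0$. Since $K_X$ is nef, Lemma~\ref{Ldouble}(a) gives
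\[ \dd(V)-\dd(V^\nu)=K_X\cdot G-2G^2\ge0. \]
So the canonical resolution $\widetilde V$ of $V^\nu$ has $\dd(\widetilde V)\le\dd(X)$. It also has $n(\widetilde V)\ge n(X)$, because it maps onto $X$. By \eqref{Eblowup}, contracting an exceptional curve does not increase $\dd-n$. This proves the claim.

Every finite subset of $R^\sharp$ lies in a ring $R_1$ obtained from $R_0$ by finitely many extensions of this kind. We may therefore choose $R_1$ so that the minimal regular model over $R^\sharp$ descends to $R_1$. The descended model is regular by faithful flatness. Its canonical divisor is nef, so it is minimal. Hence
\[ \psi(R)=\psi(R_0)\ge\psi(R_1)=\psi(R^\sharp)=\phi-1, \]
where the last equality is \eqref{Esaito}.
\end{proof}

In the other characteristics we adapt the counting argument of \cite[\S\S2--3]{OS}.

\begin{prop}\label{Podd}
If $\cha k\ne2$, then $-\Art(\tX)\le\nu(\Delta_W)$.
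\end{prop}
\begin{proof}
After a change of coordinates, $W$ is given by $y^2=t^bf(x)$, where $b\in\{0,1\}$ and $f$ is monic of degree $2g+2$. Let $l$ be the number of irreducible factors of $f$, and let $A$ be the normalization of $R[x]/(f)$. For a reduced curve $B$, let $\epsilon(B)$ be the $R$-length of $\O_{B^\nu}/\O_B$. The branch curve $B_0$ of $W$ satisfies $\epsilon(B_0)=\epsilon(\{f=0\})+b(2g+2)$. Therefore
\begin{equation}\label{Edisc}
\nu(\Delta_W)=b(4g+2)+\nu(\disc f)=2\epsilon(B_0)-2b+\nu(\disc A).
\end{equation}

The canonical resolution blows up singular points of the branch curve. Take such a point, of degree $q$ and multiplicity $\mu\ge2$. If $\mu$ is even, the exceptional curve is not in the new branch curve, and $\epsilon$ decreases by $q\mu(\mu-1)/2\ge1$. If $\mu$ is odd, it is in the new branch curve, and $\epsilon$ decreases by $q\mu(\mu-3)/2\ge0$. Let $N_1$ be the number of vertical components of the final branch curve $B\subset Y$, and let $N_0$ be the number of other components of $Y_k$. We have shown that $N_0\le\epsilon(B_0)+1-b$.

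Since $B$ is regular, $\chi(B_{\overline k})=2N_1+l$. Also $\chi(Y_{\overline k})=N_0+N_1+1$. Hence $\chi(\tX_{\overline k})=2N_0+2-l$, and
\[ -\Art(\tX)=2(N_0-1)+(2g+2-l+\delta). \]
The numbers $l$ and $\delta$ do not change over $K^\sharp$. By \cite[Proposition~2.3]{OS}, applied over $K^\sharp$, the last term is the valuation of the discriminant of the normalization of $A\otimes_RR^\sharp$. So it is at most $\nu(\disc A)$, and \eqref{Edisc} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Take $W$ minimal. If $\cha k=2$, then Proposition~\ref{Ptwo}, equation \eqref{Eblowup} and Lemmas~\ref{Lresolution} and~\ref{Lweier} give
\[ -\Art(X)\le\dd(X)\le\dd(\tX)\le\dd(W)=\nu(\Delta_C). \]
Otherwise $-\Art(X)\le-\Art(\tX)\le\nu(\Delta_C)$ by Lemma~\ref{Lcomponents} and Proposition~\ref{Podd}.
\end{proof}

\begin{eg}\label{Elog}
Let $\cha k=p$ be odd, $a\in k\setminus k^p$ and $K=k((t))$. The model $y^2=x^p-t^{p-1}x-a$ is regular with irreducible special fiber of Euler characteristic $2$, and $\nu(\Delta)=p(p-1)$. The splitting field is the Artin--Schreier extension defined by $a/t^p$. Its nontrivial characters have Swan conductor $p-1$ over $K^\sharp$. So $\delta=(p-1)^2$, and equality holds in Theorem~\ref{Tmain}. Their logarithmic Swan conductors over $K$ equal $p$, and using these would make the left side $p^2-1$.
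\end{eg}

\section{From the explicit model to the minimal model}\label{Sminimal}
In this section and the next, $k$ is algebraically closed and $g\ge2$.

Blow up a point $y$ of the special fiber of $\P^1_R$, and contract the strict transform of that fiber. This gives another smooth model of $\P^1_K$. We call its normalization $W'$ in $K(C)$ the \emph{neighbor} of $W$ at $y$. The surface in the middle is also a blowup of the new model, at a point with invariant $g+1-m(y)$, because $L$ has degree $g+1$ on a fiber. With $\gamma=m(y)-1$, Lemmas~\ref{Lweier} and~\ref{Ldouble}(b) give the formula of \cite[Lemme~9]{Liu96}:
\begin{equation}\label{Eneighbor}
\nu(\Delta_{W'})-\nu(\Delta_W)=(4g+2)(g-1-2\gamma).
\end{equation}

\subsection{Pairs and blocks}
Let $y_1,\dots,y_N$ be the points blown up in $Y\to\P^1_R$, and put $\gamma_i=m(y_i)-1\ge0$. Let $\Gamma_i$ and $\E_i$ be the strict and total transforms on $Y$ of the exceptional curve of $y_i$. Let $\Gamma_0$ and $\E_0$ be those of $\P^1_k$, and put $\gamma_0=g-1$. Write $j\to i$ if $y_j$ lies on the strict transform of the $i$th curve. The $\E_i$ are pairwise orthogonal, $\E_0^2=0$, and $\E_i^2=-1$ for $i\ge1$. Moreover
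\begin{equation}\label{Eprox}
\Gamma_i=\E_i-\sum_{j\to i}\E_j,\qquad K_{\tX}\cdot\pi^*\E_i=2\gamma_i .
\end{equation}

Suppose that a $(-1)$-curve $T$ of $\tX$ lies over $\Gamma_i$. We cannot have $\pi^*\Gamma_i=T$, since $T^2$ is odd. So either $\pi^*\Gamma_i=T+\iota T$ with $T\ne\iota T$ and $\Gamma_i^2=-1$, or $\pi^*\Gamma_i=2T$ and $\Gamma_i^2=-2$. In both cases
\begin{equation}\label{Eminusone}
\sum_{j\to i}\gamma_j=\gamma_i+1.
\end{equation}
If $i\ge1$, it follows that $\pi^*\Gamma_i=2T$ and $\Gamma_i=\E_i-\E_j$ for a single index $j$, with $\gamma_j=\gamma_i+1$. We then call $(i,j)$ a \emph{pair}.

If another component $\Gamma_h$ meets this $\Gamma_i$, then $T\cdot\pi^*\Gamma_h=1$. As $\iota T=T$, the divisor $\pi^*\Gamma_h$ must be prime. This applies to $h=j$, so $j$ is not the first index of a pair. Two pairs cannot share their second index, since $\Gamma_i\cdot\Gamma_{i'}\ge0$ for $i\ne i'$. Thus distinct pairs are disjoint.

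Let $\tau\colon\tX\to X_1$ contract the $(-1)$-curves of all pairs.

\begin{defn}
A \emph{block} is a pair, or a single index $i\ge1$ that belongs to no pair. We identify a block with the effective divisor $S=\tau_*\pi^*\E_i$ on $X_1$, where $i$ is any of its indices. Its \emph{degree} is $d(S)=K_{X_1}\cdot S$, and $w(S)$ is defined from $d(S)$ as in Theorem~\ref{Tformula}.
\end{defn}

For a single index $\tau^*S=\pi^*\E_i$, so $S^2=-2$ and $d(S)=2\gamma_i$. For a pair $\tau^*S=\frac12\pi^*(\E_i+\E_j)$, so $S^2=-1$ and $d(S)=2\gamma_i+1$. Distinct blocks are orthogonal. The blowup of $y_i$ lowers $\dd$ by $\gamma_i(4\gamma_i+6)$, and each contraction lowers it by $1$. Adding these within each block gives
\begin{equation}\label{EX1}
\nu(\Delta_W)-\dd(X_1)=\sum_{\text{blocks }S}w(S).
\end{equation}

\begin{defn}
The model $W$ is \emph{exceptional} if exactly two indices satisfy $j\to0$, and they form a pair of degree $g$. In this case $g$ is odd.
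\end{defn}

\begin{lemma}\label{Lnef}
No $(-1)$-curve of $X_1$ lies over $\Gamma_h$ for $h\ge1$. If $W$ is minimal and not exceptional, then $X_1=X$, and every block has degree at most $g-1$.
\end{lemma}
\begin{proof}
Suppose that a component $T$ of $\tX$ meets $l\ge1$ contracted curves and becomes a $(-1)$-curve. Then $T=\pi^*\Gamma_h$ for some $h\ge0$, and $2\Gamma_h^2+l=-1$. The expression \eqref{Eprox} for $\Gamma_h$ involves exactly $-\Gamma_h^2$ positive indices, including at least one from each of the $l$ pairs. So $l\le-\Gamma_h^2$, which forces $l=1$, $\Gamma_h^2=-1$ and $K_{\tX}\cdot T=0$. Let $(i,j)$ be the pair. If $h\ge1$, then $\Gamma_h=\E_j$ and $\gamma_j=0$, which is impossible. This proves the first assertion. If $h=0$, then $\Gamma_0=\E_0-\E_i$ and $\gamma_i=g-1$.

Now let $W$ be minimal and not exceptional. By \eqref{Eneighbor}, $\gamma_i\le(g-1)/2$ whenever $y_i\in\P^1_k$. This excludes the case $h=0$ above. Suppose that a $(-1)$-curve of $\tX$ lies over $\Gamma_0$. By \eqref{Eminusone} and the same bound, there are exactly two indices $i,j\to0$, with $\gamma_i+\gamma_j=g$, and the two points are not both on $\P^1_k$. Say $y_i\in\P^1_k$ and $j\to i$. Then $\gamma_j>\gamma_i$, so $K_{\tX}\cdot\pi^*\Gamma_i<0$ and $(i,j)$ is a pair. This makes $W$ exceptional, a contradiction. Hence $X_1=X$.

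If $y_j$ lies above $y_i$, then $\E_j\le\E_i$. As $K_X$ is nef, it suffices to bound the degree of a block whose first point $y_i$ is on $\P^1_k$. For a single index this was done above. Consider a pair $S=(i,j)$. If $j\to0$, then $2S\le F$, so $d(S)\le g-1$. Otherwise we can pass to the neighbor at $y_i$ and then to its neighbor at $y_j$. This changes $\nu(\Delta)$ by $(8g+4)(g-1-d(S))$, which must be nonnegative.
\end{proof}

\subsection{The exceptional case}\label{SSexc}
Let $W$ be exceptional, and let $S_1$ be the pair in the definition. Since $\Gamma_0^2=-2$ and $K_{\tX}\cdot\pi^*\Gamma_0=-2$, the special fiber of $X_1$ is $2T_0+2S_1$, where $T_0$ is a $(-1)$-curve.

For any pair $S=(i,j)$, consider the prime divisor
\[ T(S)=\tau_*\pi^*\Gamma_j=S-\sum_{S'}\mu_{S'}S', \]
where $\mu_{S'}$ counts the indices $h\to j$ in the block $S'$. By Lemma~\ref{Lnef}, $K_{X_1}\cdot T(S)\ge0$. If equality holds, then $T(S)^2=-2$ by adjunction, so $T(S)=S-S'$ for a pair $S'$ of the same degree. Starting from $S_1$, we obtain pairs $S_1,\dots,S_r$ of degree $g$ such that $T_l=T(S_l)$ equals $S_l-S_{l+1}$ for $l<r$, and $K_{X_1}\cdot T_r>0$. Every other block is contained in one of the $S'$ that occur in $T(S_r)$, so it has degree at most $g-1$.

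Orthogonality of blocks shows that $T_0,\dots,T_{r-1}$ form a chain with self-intersections $-1,-2,\dots,-2$. The chain meets the rest of the fiber only where $T_{r-1}$ crosses $T_r$ transversally. Contracting it to a point $z_0$ lowers the canonical degree of $T_r$ by $1$, so the result is $X$. Note that $F$ is divisible by $2$, and that $F_\red$ is smooth at $z_0$.

If $W$ is not exceptional, put $r=0$. In both cases, let $\mathcal S$ be the set of blocks other than $S_1,\dots,S_r$.

\begin{prop}\label{Pformula}
If $W$ is minimal, then
\[ \nu(\Delta_C)+\Art(C/K)=\sum_{S\in\mathcal S}w(S)+2(g+1)(g+2)r. \]
Moreover $\#\mathcal S\le n(X)-1$, and $0\le d(S)\le g-1$ for all $S\in\mathcal S$.
\end{prop}
\begin{proof}
We have $\dd(X)=\dd(X_1)-r$ and $w(S_l)+1=2(g+1)(g+2)$. So the formula follows from \eqref{Esaito} and \eqref{EX1}. The model $X_1$ has a component over $\Gamma_0$ and at least one more for each block, and $n(X)=n(X_1)-r$. The degrees were bounded above.
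\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tformula}]
Completion does not change the set of smooth models of $\P^1_K$, so it does not change $\nu(\Delta_C)$. Take $W$ minimal. The group $M$ is generated by the images on $X$ of the $\pi^*\Gamma_i$, and hence by $F$ and the images of the blocks. If $W$ is exceptional, the image of $S_1$ is $F/2$, contrary to the hypothesis. So the blocks form an orthogonal basis of $M/\Z F$. Up to sign, they are the vectors of square $-1$, together with the vectors of square $-2$ orthogonal to all of those. Now apply Proposition~\ref{Pformula}.
\end{proof}

\section{The conductor in the exceptional case}\label{Swild}
The integer $r$ does not contribute to $n(X)$, so we must bound it by $\phi$.

\begin{prop}\label{Pwild}
If $W$ is exceptional, then $\phi\ge(g-1)r$.
\end{prop}

We first prove a general lower bound for $\delta$. Let $Z$ be the minimal regular model with strict normal crossings, with special fiber $F_Z$. Let $\mathcal F=\Omega^1_{Z/R}(\log/\log)$ be the sheaf of relative logarithmic differentials. It is locally the cokernel of an injection $\O\to\O^2$, whose entries generate its first Fitting ideal $J$. Its determinant is $\O(\Lambda)$, where $\Lambda=K_Z+F_{Z,\red}$. The logarithmic conductor formula of Kato and Saito \cite[\S6.2]{KS} says that $\delta$ is the degree of the localized second Chern class of $\mathcal F$.

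\begin{lemma}\label{Lswan}
Let $e\ge0$ be a rational number such that $eF_Z$ is an integral divisor. If $J\subset\O(-eF_Z)$, then $\delta\ge e(2g-2)$.
\end{lemma}
\begin{proof}
Write $J=I\cdot\O(-D)$, where $I$ has finite colength. The torsion subsheaf $\mathcal T$ of $\mathcal F$ is an invertible $\O_D$-module, and $\mathcal F/\mathcal T\cong I\otimes\O(\Lambda-D)$. On a component $\Gamma$ of $D$, the residue map makes $\mathcal F|_\Gamma$ an extension of $\O_\Gamma$ by $\O(\Lambda)|_\Gamma$. Comparing degrees gives $\deg\mathcal T|_\Gamma=D\cdot\Gamma$. So $\mathcal T$ has the same numerical Chern classes as $\O_D(D)$, and the Whitney formula gives
\[ \delta=\operatorname{length}(\O/I)+D\cdot(\Lambda-D)\ge e(2g-2)+D'\cdot(\Lambda-D'). \]
Here $D'=D-eF_Z$ is effective and integral. We show that the last term is nonnegative.

A \emph{twig} is a maximal chain of rational components $C_1,\dots,C_l$ in which $C_1$ meets the rest of the fiber once and the others meet it twice. Since $g>0$, the twigs are disjoint, and each is attached to a component that lies in no twig. Let $\mu_i$ be the multiplicity of $C_i$ in $F_Z$, and let $\mu$ be that of the component to which the twig is attached. The relations $F_Z\cdot C_i=0$ and $C_i^2\le-2$ give $\mu_1\mid\mu_i$ and $\mu\ge2\mu_1$. The integral divisors $U_i=\sum_{j\le i}(\mu_j/\mu_1)C_j$ are pairwise orthogonal, and $\Lambda\cdot U_i=-1$.

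For a component $\Gamma$ in no twig, put $\Gamma^*=\Gamma+\sum(\mu_1/\mu)U_l$, summed over the twigs attached to $\Gamma$. This divisor is orthogonal to all twig components. Suppose that $\Gamma$ carries $v$ twigs and meets the remaining components $u$ times. Then
\[ \Lambda\cdot\Gamma^*\ge2g(\Gamma)-2+u+v/2. \]
The right side is nonnegative if $u\ge1$, because a rational $\Gamma$ with $u=1$ and $v\le1$ would lie in a twig. If $u=0$, then $\Gamma^*$ is a positive multiple of $F_Z$. So $\Lambda\cdot\Gamma^*\ge0$ in every case.

The projection $D^*$ of $D'$ orthogonal to the twigs is a nonnegative combination of the $\Gamma^*$. Summing over the divisors $U=U_i$ of all twigs, we obtain
\[ D'\cdot(\Lambda-D')=\Lambda\cdot D^*-(D^*)^2+\sum_U\frac{(D'\cdot U)(D'\cdot U+1)}{-U^2}. \]
Every term is nonnegative, since $D'\cdot U$ is an integer.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pwild}]
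Since $F_\red\le F/2$ and $K_X$ is nef, adjunction gives $2p_a(F_\red)-2\le g-1$. So $\dim H^{G_K}\le g+1$ by Lemma~\ref{Lcomponents}, and $\phi\ge g-1+\delta$. It remains to show that $\delta\ge(g-1)(r-1)$. We may assume that $r\ge2$.

\emph{Step 1: An equation near the special fiber.}
Number the points of $S_1,\dots,S_r$ as $y_1,\dots,y_{2r}$, and choose the coordinate $x$ so that $y_1$ is $x=t=0$. Then $y_2$ is the node of the fiber after the first blowup. Each later $y_i$ lies only on the exceptional curve of $y_{i-1}$, by \S\ref{SSexc}. Hence $x$ and $t$ have orders $1$ and $2$ along $\Gamma_{2r}$.

A horizontal curve that crosses $\Gamma_{2r}$ transversally at a general point is therefore defined by an Eisenstein polynomial $\xi(x)=x^2+a_1x+a_0$. The curve $\xi=0$ is regular and passes through all $2r$ points, so $\xi$ has order $2r$ along $\Gamma_{2r}$. The curves over $\Gamma_0,\dots,\Gamma_{2r-1}$ are exactly those that map to $z_0$. It follows that, at every point of $F\setminus\{z_0\}$,
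\begin{equation}\label{Exi}
x^2/t\text{ is a unit}\qquad\text{and}\qquad\eta=\xi(x)/t^r\text{ is regular.}
\end{equation}
Adding a high power of $t$ to $a_1$, we may assume that $\xi$ has distinct roots $\alpha,\alpha'$. Put $c=\nu(\disc\xi)=\min\{2\nu(a_1),2\nu(2)+1\}$. Then $x^c$ divides $\xi'(x)=2x+a_1$ at the same points.

\emph{Step 2: We have $c\ge r$.}
Suppose not. The function $\theta=(x-\alpha)/(\alpha'-\alpha)$ satisfies $\theta^2-\theta=t^r\eta/\disc\xi$, and the right side vanishes along $F\setminus\{z_0\}$. So the normalization $X'$ of $X$ in $K(\alpha)(C)$ is \'etale over $X\setminus\{z_0\}$ and split over $F_\red\setminus\{z_0\}$. By purity of the branch locus, it is \'etale over $X$. Since $F_\red$ is smooth at $z_0$, it is split over $F_\red$. Thus $X'$ has connected generic fiber and disconnected special fiber, contrary to Zariski's connectedness theorem. (In particular, $r\ge2$ can occur only if $\cha k=2$.)

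\emph{Step 3: The ideal $J$.}
The map $Z\to X$ is an isomorphism over $z_0$. So \eqref{Exi} holds at a general closed point of each component of $F_Z$. At such a point choose regular parameters $u,v$, where $u$ defines the component, and let $2\mu$ be its multiplicity. The completed local ring is $R[[u,v]]/(\Theta)$, where $\Theta=t-\varepsilon u^{2\mu}$ for a unit $\varepsilon$. There $\mathcal F$ has generators $d\log u$ and $dv$, with the relation $d\log(\varepsilon u^{2\mu})=0$. Hence
\[ tJ=\bigl(u\,\partial\Theta/\partial u,\ \partial\Theta/\partial v\bigr), \]
and this holds for any generator of the ideal $(\Theta)$.

Lift $x$ and $\eta$ to $\tilde x,\tilde\eta\in R[[u,v]]$, with $\tilde x$ equal to $u^\mu$ times a unit. The element $\xi(\tilde x)-t^r\tilde\eta$ lies in $(\Theta)$. It is congruent to $a_0$ modulo the square of the maximal ideal, so it is a generator. Differentiating it gives $tJ\subset(x\xi'(x),t^r)$. Therefore
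\[ J\subset(x^{c-1},x^{2r-2})\subset(x^{r-1}). \]
Lemma~\ref{Lswan} with $e=(r-1)/2$ completes the proof.
\end{proof}

\section{Proof of the converse inequality}\label{Sconverse}

\subsection{Paths of Weierstrass models}
The normal Weierstrass models form a tree under the neighbor relation, namely the tree of smooth models of $\P^1_K$.

\begin{lemma}\label{Lpath}
Let $k$ be algebraically closed. Suppose that $W$ is exceptional, or that all its blocks have degree at most $g-1$. Then $W$ is minimal. If $W'$ lies on the path from $W$ to another minimal model, then either $W'$ is minimal, or $g$ is even, $n(X)\ge2$ and $\nu(\Delta_{W'})=\nu(\Delta_W)+4g+2$.
\end{lemma}
\begin{proof}
A path from $W$ is given by a sequence of points, each lying on the exceptional curve of the previous one and on no other component. An initial segment of the sequence consists of points $y_i$. The remaining points lie over a point where the double cover is regular, and they have $m\le1$. Indeed, after blowing them up and resolving we get a regular model dominating $\tX$. It has the same $\lambda_1$ as $\tX$, while each blowup gives a drop of $m(m-1)/2$.

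We measure the change in $\nu(\Delta)$ along the path by \eqref{Eneighbor}, in units of $4g+2$. A point outside the initial segment contributes a positive amount. A single index of degree $d$ contributes $g-1-d$. A pair of degree $d$ contributes $g-d$, and then $g-2-d$ if its second point is on the path. In the exceptional case only $y_1$ can be in the initial segment, and it contributes $0$.

So every block contributes a nonnegative total, and $W$ is minimal. If the path ends at a minimal model, all these totals vanish. A model on the path can then fail to be minimal only in the middle of a pair of degree $g-1$. Such a pair forces $g$ to be even and $n(X)\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tconverse}]
First let $k$ be algebraically closed, and put $s=2\lfloor g/2\rfloor+1$. A pair in $\mathcal S$ has odd degree at most $g-1$, hence at most $s-2$, so $w(S)\le2s(s-1)-1$. A single index has $w(S)\le g(g+1)-2$, which is smaller. Lemma~\ref{Lcomponents} and Proposition~\ref{Pformula} give
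\[ \nu(\Delta_C)\le\phi+2(g+1)(g+2)r+2s(s-1)(n(X)-1). \]
If $g$ is even, then $r=0$, and the right side is at most $2g(g+1)(-\Art(C/K))$. If $g$ is odd, Proposition~\ref{Pwild} gives
\[ \nu(\Delta_C)\le\frac{(2g+1)(g+3)}{g-1}\,\phi+2g(g-1)(n(X)-1). \]
For $g=3$ the two coefficients are $21$ and $12$. For $g\ge5$ the second is the larger. This proves the bounds when $k=\overline k$.

Now let $R$ be any discrete valuation ring with perfect residue field. Let $W$ be a minimal Weierstrass model over its completed strict henselization. The Galois group of $k$ acts on the tree of Weierstrass models. The fixed vertices form a nonempty subtree. Each of them is defined over $R$, because it is reached from a model over $R$ by taking neighbors at $k$-rational points. Let $W'$ be the fixed vertex nearest to $W$. Then $W'$ lies on the path from $W$ to one of its conjugates. By Lemmas~\ref{Lnef} and~\ref{Lpath}, $\nu(\Delta_{W'})-\nu(\Delta_W)$ is $0$ for odd $g$, and at most $(4g+2)(-\Art(C/K))$ for even $g$. Since $\nu(\Delta_C)\le\nu(\Delta_{W'})$, the bounds follow. Examples~\ref{Eone}--\ref{Ethree} show that they are attained.
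\end{proof}

\subsection{Examples}
When $\cha k\neq2$, the invariant $m(y)$ is half the multiplicity of the branch curve at $y$, rounded down.

\begin{eg}\label{Eone}
Let $s=2\lfloor g/2\rfloor+1$, and consider $y^2=(x^s-t^{2s})(x^{2g+2-s}-1)$ over $\C((t))$. The canonical resolution blows up two points, of multiplicities $s$ and $s+1$. They form a pair of degree $s-2$, so the equation is minimal. Hence $\nu(\Delta_C)=2s(s-1)$, and $-\Art(C/K)=1$ by Proposition~\ref{Pformula}. The ratio is $2g(g+1)$ for even $g$ and $2g(g-1)$ for odd $g$.
\end{eg}

\begin{eg}\label{Etwo}
Let $g$ be even, let $K=\mathbb R((t))$, and consider
\[ y^2=t\bigl((x-i)^{g+1}-t^{g+1}\bigr)\bigl((x+i)^{g+1}-t^{g+1}\bigr). \]
This model $W'$ has $\nu(\Delta_{W'})=2g^2+6g+2$. Over $\C((t))$, its neighbor $W$ at $x=i$ has exactly one block, a pair of degree $g-1$, and $\nu(\Delta_W)=2g(g+1)$. So $-\Art(C/K)=1$. The path from $W$ to any other model defined over $\mathbb R[[t]]$ passes through $W'$ and then avoids $x=\pm i$. By the proof of Lemma~\ref{Lpath}, every step after $W'$ increases $\nu(\Delta)$. Hence $\nu(\Delta_C)=2g^2+6g+2$.
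\end{eg}

\begin{eg}\label{Ethree}
The genus $3$ equation $y^2=t(x^8-t^4)$ over $\C((t))$ is resolved by blowing up points of multiplicities $5$ and $6$. It is exceptional, with $r=1$ and $\mathcal S=\emptyset$. So $\nu(\Delta_C)=42$ and $-\Art(C/K)=42-40=2$.
\end{eg}

\begin{eg}\label{Eimperfect}
Let $k$ be separably closed of characteristic $3$, let $a\in k\setminus k^3$, and let $K=k((t))$. Put $\xi=x^3-t^2x-a$. For $e\ge2$, consider the genus $7$ curve $y^2=\xi^5-t^{10e}$.

The canonical resolution blows up $2e$ points above $\xi=t=0$, of multiplicities alternately $5$ and $6$. Its fiber has $2e+1$ components, of which $e$ are contractible. The branch points are $\infty$ and five Galois orbits, each generating the splitting field of $\xi$. So $\delta=20$ by Example~\ref{Elog}, and $-\Art(C/K)\le e+34$.

The splitting field of $\xi$ embeds in $\overline k((t))$ with ramification index $1$. There the curve has the equation $y^2=t((x^3-x)^5-t^{10e-15})$. All its blocks have degree at most $4$, so it is minimal, and $\nu(\Delta_C)\ge120e-150$. For large $e$, the ratio $\nu(\Delta_C)/(-\Art(C/K))$ therefore exceeds $c(7)=84$.
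\end{eg}

\end{document}
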